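\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{Conj}[thm]{Conjecture}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\QCH}{{\rm QCH}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Kos}{{\rm Kos}}
\newcommand{\ch}{{\rm ch}}

\title[Frobenius and the $p$-adic triviality of Chow groups]{Rational curves, Frobenius and the $p$-adic triviality of Chow groups of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

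\begin{abstract}
The rational Chow group of $r$-cycles on a smooth complete intersection of multidegree $(d_1,\dots,d_s)$ in $\p^n$ is conjectured to be trivial when $r\max d_j+\sum d_j\le n$. Over a perfect field of characteristic $p$, we prove this after $p$-adic completion, in the whole conjectured range and with arbitrary singularities allowed. The reason is that Frobenius, as an algebraic correspondence, is divisible by a high power of $p$. For large $p$ this power is exactly the one in the Ax--Katz theorem, and we obtain a cycle-theoretic proof of that theorem for smooth complete intersections.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The triviality conjecture}

Let $Y\subset\p^n$ be the zero scheme of $s\ge1$ forms $f_1,\dots,f_s$ of positive degrees $d_1,\dots,d_s$. Throughout, we assume $\sum d_j\le n$ and we set
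$$
d:=\max_j d_j,\qquad \sigma:=\frac{n+1-\sum_j d_j}{d},\qquad \kappa:=\lceil\sigma\rceil .
$$
The group $\QCH_r(Y):=\CH_r(Y)\otimes\Q$ is called trivial when it is one-dimensional. Hodge theory suggests the following statement, see \cite[Conjecture 1.9]{Pa}.

\begin{Conj}\label{conj}
If $Y$ is a smooth complete intersection and
$$rd+\sum_j d_j\le n,$$
that is, if $r<\sigma$, then $\QCH_r(Y)$ is trivial.
\end{Conj}

This is known for $r=0$ \cite{Ro}, for intersections of quadrics \cite{Ot2}, and in some cases of small degree and dimension. The general results, due to Paranjape \cite{Pa}, Esnault--Levine--Viehweg \cite{ELV}, Otwinowska \cite{Ot1} and Hirschowitz--Iyer \cite{HI}, rely on covering $Y$ by linear spaces. This requires $n$ to be much larger than the conjecture predicts. For hypersurfaces, the bound in \cite{Ot1,HI} is
$$
(r+1)(n-r)+1\ge\binom{d+r+1}{r+1},
$$
to be compared with $n\ge(r+1)d$. The purpose of this paper is to reach the conjectured bound, in characteristic $p$ and with $p$-adic coefficients.

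\subsection{Frobenius and the Ax--Katz theorem}

Over $\F_q$, Ax \cite{Ax} and Katz \cite{Ka} proved the congruence
\begin{equation}\label{AK}
\#Y(\F_q)\equiv\#\p^n(\F_q)\pmod{q^\kappa}.
\end{equation}
Conjecture \ref{conj} would explain it geometrically. The primitive motive of $Y$ would be divisible by the $\kappa$-th power of the Lefschetz motive, and this would account for the factor $q^\kappa$ in Frobenius.

A proof of \eqref{AK} by algebraic cycles is asked for in \cite[\S1.4]{BER}. Modulo $q$, such proofs were given by Esnault \cite{Es} for smooth Fano varieties and by Bloch--Esnault--Levine \cite{BEL} for singular hypersurfaces. Modulo higher powers of $q$, Fakhruddin \cite{Fa} obtains congruences from the triviality of Chow groups, hence only in the range where this triviality is known.

\subsection{Our divisibility theorem}

We show that the divisibility of Frobenius can be established directly on cycles. Write $H$ for the hyperplane class.

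\begin{thm}\label{frob}
Let $Y$ be a smooth complete intersection over a field of characteristic $p$. Let $q=p^m$, and let $\Gamma$ be the graph of the relative Frobenius morphism $Y\to Y^{(q)}$. There are a cycle $Z$ with \emph{integer} coefficients and classes $\eta_b\in\QCH_b(Y)$ such that
$$
[\Gamma]=p^e\,[Z]+\sum_b\eta_b\times H^b\qquad\text{in }\QCH_{n-s}(Y\times Y^{(q)}),
$$
where $e\ge m\sigma-4n-1$. If $p>2nd$, one can take $p^e=q^\kappa$.
\end{thm}

Intersecting with the diagonal, we get \eqref{AK} with no use of character sums or of a Weil cohomology.

\begin{corollary}\label{count}
The congruence \eqref{AK} holds for smooth complete intersections when $p>2nd$.
\end{corollary}

\subsection{The main theorem}

Let $\CH_r(Y)^0\subset\CH_r(Y)$ be the subgroup of classes of degree zero. In the next statement $Y$ may be singular, nonreduced, or of excess dimension.

\begin{thm}\label{main}
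Let $k$ be a perfect field of characteristic $p$, and let $Y\subset\p^n_k$ be defined by equations of degrees $d_1,\dots,d_s$. If
$$rd+\sum_j d_j\le n,$$
then $p^c\,\CH_r(Y)^0$ is $p$-divisible, for an integer $c$ depending only on $p$, $n$ and the $d_j$. In particular, the degree induces an isomorphism
$$
\Big(\varprojlim_m\CH_r(Y)/p^m\Big)\otimes\Q\;\simeq\;\Q_p .
$$
More generally, the same holds if $[k:k^p]=p^\epsilon$ and $(r+\epsilon)d+\sum d_j\le n$.
\end{thm}

For $5$-cycles and multidegree $(20,30)$, the example considered in \cite{HI}, the bound given there for rational triviality is about $370\,000$. Theorem \ref{main} applies from $n=200$ on.

Recall Bass's conjecture \cite{Ba}: the group $K_0$ of a regular scheme of finite type over $\Z$ is finitely generated.

\begin{corollary}\label{bass}
Let $Y$ be a smooth complete intersection over a finite field. If $K_0(Y)$ is finitely generated, then Conjecture \ref{conj} holds for $Y$. Thus Bass's conjecture implies Conjecture \ref{conj} over $\overline\F_p$.
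\end{corollary}

\subsection{What remains open}

We do not prove Conjecture \ref{conj} itself. Over a perfect field of characteristic $p$, the remaining question is whether the $p$-divisible group in Theorem \ref{main} is torsion. When $k$ is algebraically closed, algebraically trivial cycles form a divisible group, so the content of the theorem lies in cycles modulo algebraic equivalence. We prove nothing in characteristic zero, where the conjecture is tied to the generalized Hodge conjecture \cite{Vo}.

\subsection{Rational curves instead of linear spaces}

We use parametrized rational curves $\gamma$ on $Y$ of degree $\nu$ close to $q/d$. The infinitesimal group $\mu_q$ acts on them by rescaling the parameter. The point $\gamma(\infty)$ is invariant. The point $\gamma(1)$ is not, but its image under Frobenius is. These two points define an equivariant correspondence from $Y$ to $Y^{(q)}$, which we compute by a fixed point formula. One fixed component contributes Frobenius multiplied by an explicit factor, and the others contribute decomposable classes. The factor has a denominator of size about $q^\sigma$. Since the total is integral, Frobenius has to absorb this denominator.

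Several ingredients come from elsewhere. Localization on spaces of parametrized curves is Givental's method \cite{Gi}, and our factor is a term of the $K$-theoretic hypergeometric series familiar from quantum $K$-theory (compare \cite{GL}), evaluated at a root of unity. The fixed point formula is a special case of Thomason's \cite{Th}; we prove what we need. Cyclic symmetries of $\p^1$ also underlie quantum Steenrod and Adams operations \cite{SW,BL}. The use of Frobenius eigenvalues on Chow groups goes back to Soul\'e \cite{So}. To our knowledge, the new point is the invariant evaluation map provided by Frobenius, and the divisibility that it forces.

\subsection{The base field}

From now on $k$ is any field of characteristic $p>0$; only \S\ref{chow} assumes that $[k:k^p]$ is finite. Schemes are separated and of finite type over $k$. For $q=p^m$ we write $Y':=Y^{(q)}$. It is defined by the forms $f'_j$ obtained by raising the coefficients of $f_j$ to the power $q$. The relative Frobenius $\varphi:Y\to Y'$ raises the coordinates to the power $q$.

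\section{Tautological classes}\label{taut}

In this section, we describe the classes on $Y$ which come from the ambient space.

For a scheme $W$, let $G(W)$ be the Grothendieck group of coherent sheaves, tensored with $\Zp$. A bounded complex has a class, the alternating sum of its homology sheaves. Let $F_jG(W)$ be the filtration by dimension of support, and $\gr_jG(W)$ its graded pieces. We write $h$ for the class of $\OO(-1)$, so that
$$G(\p^n)=\Zp[h]/(1-h)^{n+1}.$$
This ring acts on $G(Y\times S)$ for every scheme $S$. The submodule $F_jG(\p^n)$ is the ideal generated by $(1-h)^{n-j}$. Direct image to $\p^n$ defines the degree
$$\deg:\gr_jG(Y)\to\gr_jG(\p^n)=\Zp .$$

The homology of the Koszul complex $\Kos(f)$ of $f_1,\dots,f_s$ on $\p^n$ is killed by the $f_j$. It therefore defines a class $o_Y\in G(Y)$, which is $[\OO_Y]$ when $Y$ is a complete intersection. We put
$$
\TT(Y):=G(\p^n)\cdot o_Y\subset G(Y),\qquad \delta:=d_1\cdots d_s .
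$$

\begin{lemma}\label{basis}
For $0\le j\le n-s$, the class $\tau_j:=(1-h)^{n-s-j}o_Y$ lies in $F_jG(Y)$, and its image in $\gr_jG(Y)$ has degree $\delta$. The module $\TT(Y)\cap F_rG(Y)$ is spanned by the $\tau_j$ with $j\le r$.
\end{lemma}

\begin{proof}
Multiplication by $1-h$ lowers the filtration by one. So does the operation of tensoring with the Koszul complex of a single form $g$, viewed with supports in $\{g=0\}$. Indeed, for an integral subscheme $W$, this operation sends $[\OO_W]$ to the class of the divisor of $g$ if $g$ does not vanish on $W$, and to $(1-h^{\deg g})[\OO_W]$ otherwise. Hence $o_Y\in F_{n-s}$, $\tau_j\in F_j$ and $(1-h)^{n-s+1}o_Y=0$. In particular the $\tau_j$ span $\TT(Y)$.

The image of $\tau_j$ in $G(\p^n)$ is $(1-h)^{n-s-j}\prod_i(1-h^{d_i})$, whose leading term is $\delta(1-h)^{n-j}$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{stable}
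We have $q^{s(n+1)}\varphi_*\TT(Y)\subset\TT(Y')$.
\end{lemma}

\begin{proof}
By d\'evissage, we may work with sheaves on $\p^n$ which are supported on $Y$ set-theoretically. The Koszul complex of a product of two forms is, up to quasi-isomorphism and twist, an extension of the Koszul complexes of the factors. Hence the Koszul complex of $f_1^q,\dots,f_s^q$ has class $U\cdot o_Y$, where
$$U:=\prod_j\big(1+h^{d_j}+\dots+h^{(q-1)d_j}\big).$$
This complex is the pull-back of $\Kos(f')$ by the Frobenius $\varphi$ of $\p^n$. The projection formula gives
$$\varphi_*(xU\cdot o_Y)=\varphi_*(x)\cdot o_{Y'}\in\TT(Y')\qquad\text{for all }x\in G(\p^n).$$
Finally $U\equiv q^s$ modulo $1-h$, so $U$ divides $q^{s(n+1)}$ in $G(\p^n)$.
\end{proof}

For a scheme $S$, we denote by $\DD\subset G(Y'\times S)$ the submodule spanned by the external products of elements of $\TT(Y')$ with elements of $G(S)$. We also write $\varphi$ for $\varphi\times{\rm id}_S$. Both of our theorems will be deduced from the following one.

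\begin{thm}\label{key}
Let $q=p^m$. There are an integer $e\ge\max(0,m\sigma-3n-1)$ and a power $D$ of $p$, depending only on $q$, $n$ and the $d_j$, such that for every scheme $S$ and every $\alpha\in G(Y\times S)$,
$$
D\,\varphi_*\alpha\;\in\;D\,p^e\,G(Y'\times S)+\DD .
$$
If $q=p>2nd$, one can take $e=\kappa$.
\end{thm}

The factor $D$ only accounts for torsion. The proof occupies the next two sections.

\section{Rational curves and a fixed point formula}\label{curves}

Throughout this section, we fix an integer $\nu\ge1$ with $d\nu<q$, and a primitive $q$-th root of unity $\zeta$ in characteristic zero. We set
$$
\Lambda:=\Zp[\zeta],\qquad R:=\Lambda[h]/(1-h)^{n+1}.
$$
The ring $R$ is free over $\Lambda$, and $R[1/p]$ is a local Artinian ring with residue field $\Q(\zeta)$. Since $d\nu<q$, the element
\begin{equation}\label{defI}
I:=\frac{\prod_{j=1}^s\prod_{c=1}^{d_j\nu}(1-h^{d_j}\zeta^c)}{\prod_{c=1}^{\nu}(1-h\zeta^c)^{n+1}}
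\end{equation}
is a unit of $R[1/p]$. Our goal is to show that $\varphi_*\circ I$ is integral modulo $\DD$.

\begin{pro}\label{lef}
There is a power $D$ of $p$, depending only on $q$, $n$, $\nu$ and the $d_j$, such that $DI\in R$ and
$$
\varphi_*\big((DI)\cdot\alpha\big)\;\in\;D\,\big(G(Y'\times S)\otimes\Lambda\big)+\DD\otimes\Lambda
$$
for all $\alpha\in G(Y\times S)\otimes\Lambda$.
\end{pro}

\subsection{Equivariant sheaves}

The group scheme $\mu:=\mu_q$ over $k$ has a single point. An action of $\mu$ on a scheme $W$ is thus a $\Z/q$-grading of the sheaf of algebras $\OO_W$, and an equivariant sheaf is a graded module. Every open subset $W^\circ\subset W$ is invariant.

An equivariant coherent sheaf on $W^\circ$ extends to one on $W$. To see this, choose a coherent extension inside its direct image, and take the subsheaf generated by the homogeneous components of the sections of this extension.

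Let $\chi$ be the standard character of $\mu$. We write $G^\mu(W)$ for the Grothendieck group of equivariant coherent sheaves, tensored with $\Lambda$ over $\Z[\chi]/(\chi^q-1)$ through $\chi\mapsto\zeta$. It is covariant for proper equivariant morphisms. By the above, $G^\mu(W)\to G^\mu(W^\circ)$ is onto. When the action is trivial, $G^\mu(W)=G(W)\otimes\Lambda$.

\subsection{The space of curves}

Let $V:=k^{n+1}$, so that $\p^n$ is the space of lines in $V$. On $Y$, with the trivial action, consider the bundles
$$
V_a:=V\otimes\OO_Y\quad(0\le a<\nu),\qquad V_\nu:=\OO_Y(-1)\subset V\otimes\OO_Y .
$$
Let $\pi:\Pi\to Y$ be the bundle of lines in $\bigoplus_aV_a\otimes\chi^{a-\nu}$. A point of $\Pi$ consists of a point $x\in Y$ and a nonzero polynomial
$$\gamma(t)=\gamma_0+\gamma_1t+\dots+\gamma_\nu t^\nu$$
with coefficients in $V$, taken up to a scalar, such that $\gamma_\nu$ lies on the line $x$. The group $\mu$ acts by rescaling $t$. The coefficient $\gamma_a$ is an invariant section of $\pi^*V_a\otimes\chi^{a-\nu}\otimes\OO_\Pi(1)$.

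Expand
$$f_j(\gamma(t))=\sum_{b=0}^{d_j\nu}f_{j,b}\,t^b .$$
Then $f_{j,b}$ is an invariant section of $\OO_\Pi(d_j)\otimes\chi^{b-d_j\nu}$. The top coefficient $f_{j,d_j\nu}=f_j(\gamma_\nu)$ is identically zero on $\Pi$. Let $\KK$ be the Koszul complex of the other coefficients $f_{j,b}$, $b<d_j\nu$, and let $Q\subset\Pi$ be their zero scheme. We need no information on the dimension or the singularities of $Q$.

Let $\Pi^\circ\subset\Pi$ be the open set where $\gamma(1)\neq0$, and $Q^\circ:=Q\cap\Pi^\circ$. On $Q$ we have $f_j(\gamma(1))=\sum_bf_{j,b}=0$. Hence $\gamma\mapsto\gamma(1)$ is a morphism $Q^\circ\to Y$. Composing with $\varphi$, we get
$$
\psi:Q^\circ\to Y',\qquad \gamma\mapsto\gamma(1)^{[q]}=\sum_a\gamma_a^{[q]},
$$
where $[q]$ raises each coordinate to the power $q$. Every $\gamma_a^{[q]}$ has weight zero, because $\chi^q=1$. Therefore \emph{the morphism $\psi$ is $\mu$-invariant}. This is the place where the characteristic is used.

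For $0\le a\le\nu$, let $\Pi_a\subset\Pi$ be the bundle of lines in $V_a$, that is, the locus where $\gamma=\gamma_at^a$. It is contained in $\Pi^\circ$, and it is the zero scheme of the regular section $(\gamma_b)_{b\ne a}$. We call $\KK_a$ the Koszul complex of this section.

\subsection{Proof of Proposition \ref{lef}}

By linearity, we may assume that $\alpha$ is the class of a coherent sheaf $\EE$ on $Y\times S$. We omit pull-backs of vector bundles from the notation.

\medskip
\emph{An integral class.} The homology of $\KK\otimes\pi^*\EE$ is killed by the ideal of $Q$, so it defines a class in $G^\mu(Q^\circ\times S)$. We push it forward by the graph of $\psi$, which is an equivariant closed immersion
$$Q^\circ\times S\hookrightarrow\Pi^\circ\times Y'\times S .$$
We then extend the result, in any way, to a class $\beta\in G^\mu(\Pi\times Y'\times S)$. The projection ${\rm pr}:\Pi\times Y'\times S\to Y'\times S$ is proper and invariant, so we obtain
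$${\rm pr}_*\beta\in G(Y'\times S)\otimes\Lambda .$$

\medskip
\emph{A partition of unity.} Let $L$ be the class of $\OO_\Pi(-1)$. The polynomial ring $R[L]$ acts on $G^\mu(\Pi\times Y'\times S)$, with $h$ acting as $\pi^*\OO_Y(-1)$. Tensoring with $\KK_a$ is multiplication by $\xi_a:=\prod_{b\neq a}P_b$, where
$$
P_b:=(1-\zeta^{\nu-b}L)^{n+1}\quad(b<\nu),\qquad P_\nu:=1-h^{-1}L .
$$
The numbers $\zeta^{\nu-b}$ are distinct, since $\nu<q$. Thus the $P_b$ are pairwise coprime in $\Q(\zeta)[L]$ after setting $h=1$. As $1-h$ is nilpotent, the $\xi_a$ generate the unit ideal of $R[1/p][L]$. Choose $u_a\in R[L]$ and a power $D_0$ of $p$ with
\begin{equation}\label{unity}
\sum_{a=0}^\nu u_a\xi_a=D_0 .
\end{equation}
This choice depends only on $q$, $n$ and $\nu$.

The homology of $\KK_a$ tensored with any sheaf is killed by the ideal of $\Pi_a$, and $\Pi_a\subset\Pi^\circ$. Hence $\xi_a\beta$ can be computed over $\Pi^\circ$, where $\beta$ is known. It is the direct image, by the graph of $\psi$, of the class
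$$
\beta_a:=[\KK_a\otimes\KK\otimes\pi^*\EE]=[\KK|_{\Pi_a}\otimes\pi_a^*\EE]\;\in\;G^\mu\big((Q\cap\Pi_a)\times S\big).
$$
Here $\pi_a$ is the restriction of $\pi$ to $\Pi_a$. The second equality holds because the equations of $\Pi_a$ are locally coordinates along the fibers of $\pi$, so that $\KK_a\otimes\pi^*\EE$ resolves $\pi_a^*\EE$. From \eqref{unity} we get
\begin{equation}\label{sum}
D_0\,{\rm pr}_*\beta=\sum_{a=0}^\nu(\psi\times{\rm id}_S)_*(u_a\beta_a).
\end{equation}

\medskip
\emph{The term $a=\nu$.} We have $\Pi_\nu=Y$. On it, $L=h$, the morphism $\psi$ is $\varphi$, and all the sections defining $\KK$ vanish. Therefore
$$\beta_\nu=\prod_j\prod_{c=1}^{d_j\nu}(1-h^{d_j}\zeta^c)\cdot\alpha .$$
Now substitute $L=h$ in \eqref{unity}. For $a<\nu$ the polynomial $\xi_a$ contains the factor $P_\nu$, which becomes zero. What remains is
$$u_\nu(h)\prod_{c=1}^\nu(1-h\zeta^c)^{n+1}=D_0 .$$
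So $D_0I\in R$, and the term $a=\nu$ of \eqref{sum} is $\varphi_*((D_0I)\cdot\alpha)$.

\medskip
\emph{The terms $a<\nu$.} We have $\Pi_a=Y\times\p^n$, the second coordinate being $y=[\gamma_a]$. On it, $f_{j,b}$ vanishes for $b\neq d_ja$ and equals $f_j(y)$ for $b=d_ja$. The latter section does occur in $\KK$, because $d_ja<d_j\nu$. Hence $Q\cap\Pi_a=Y\times Y$, and $\psi(x,y)=\varphi(y)$ there.

Moreover $\KK|_{\Pi_a}$ is the tensor product of $\Kos(f)$, on the second factor, with a complex having zero differential, whose terms are sums of sheaves $\OO_{\p^n}(i)$ twisted by characters. Consequently $u_a\beta_a$ is a $\Lambda$-linear combination of external products
$$(h^i\alpha)\boxtimes(h^{i'}o_Y)\qquad\text{on }(Y\times S)\times Y .$$
The direct image of such a product in $Y'\times S$ is
$$\varphi_*(h^{i'}o_Y)\boxtimes{\rm pr}_{S*}(h^i\alpha).$$
By Lemma \ref{stable}, it lies in $\DD$ after multiplication by $q^{s(n+1)}$.

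\medskip
Multiplying \eqref{sum} by $q^{s(n+1)}$, we obtain the proposition with $D:=q^{s(n+1)}D_0$. \qed

\section{The $p$-adic estimate}\label{estimate}

This section is devoted to the denominator of $I$ and to the proof of Theorem \ref{key}. The ring $\Lambda$ is a discrete valuation ring, totally ramified of degree $q-q/p$ over $\Zp$, with uniformizer $1-\zeta$. We normalize its valuation $v$ by $v(p)=1$. We put $A:=n+1-\sum d_j$, so that $A=\sigma d$ and $1\le A\le n$.

\begin{lemma}\label{val}
Assume $q>d$ and take $\nu:=\lfloor(q-1)/d\rfloor$. Then $I^{-1}=\theta J$ with $J\in R$ and $\theta\in\Q(\zeta)$ satisfying
$$v(\theta)\ge m\sigma-3n-1 .$$
If $q=p>2nd$, then $v(\theta)>\kappa-1$.
\end{lemma}

\begin{proof}
For $0<c<q$ we have
$$
v(1-\zeta^c)=\frac{p^{v(c)}}{q-q/p}\le\frac1{p-1}.
$$
We first remove the dependence on $h$. Choose $\varpi\in\Lambda$ of valuation $1/(p-1)$, and let $R'\subset R[1/p]$ be the $\Lambda$-algebra generated by the nilpotent element $(1-h)/\varpi$. Then $\varpi^nR'\subset R$. Each factor of \eqref{defI} can be written
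$$
1-h^i\zeta^c=(1-\zeta^c)\Big(1+\zeta^c\,\frac{1-h^i}{1-\zeta^c}\Big),
$$
and the second factor on the right is a unit of $R'$. So $I^{-1}=\theta_0J_0$, where $J_0\in R'$ and $\theta_0$ is the value of $I^{-1}$ at $h=1$. We take $\theta:=\theta_0\varpi^{-n}$ and $J:=\varpi^nJ_0$. Setting $w(x):=\sum_{c=1}^xv(1-\zeta^c)$, we have
\begin{equation}\label{vtheta}
v(\theta)=(n+1)\,w(\nu)-\sum_jw(d_j\nu)-\frac n{p-1}.
\end{equation}

Next we estimate $w(x)$ for $0\le x<q$. We have
$$
\sum_{c=1}^xp^{v(c)}=x+\sum_{l=1}^{m-1}(p^l-p^{l-1})\Big\lfloor\frac x{p^l}\Big\rfloor .
$$
Dropping the integer parts increases this sum by less than $q/p$. Hence, with $\lambda:=m+1/(p-1)$,
$$
\frac{\lambda x}q-1\le w(x)\le\frac{\lambda x}q .
$$
Since $d\nu\ge q-d$ and $\lambda\le m+1\le q$, formula \eqref{vtheta} gives
$$
v(\theta)\ge\frac{\lambda A\nu}q-(2n+1)\ge\lambda\sigma-A-(2n+1)\ge m\sigma-3n-1 .
$$

Finally, suppose $q=p>2nd$. Then $w(x)=x/(p-1)$ and $\nu\ge2n$. We use $A\ge(\kappa-1)d+1$, $\,d\nu\ge p-d$ and $(\kappa-1)(d-1)<n$ to get
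$$
(p-1)\,v(\theta)=A\nu-n\ge(\kappa-1)(p-d)+\nu-n>(\kappa-1)(p-1). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The statement is trivial with $e=0$. This settles the case $q\le d$, where $m\sigma\le A\le n$. For $q>d$, take $\nu$, $\theta$ and $J$ as in Lemma \ref{val}. For the same reason we may assume $v(\theta)>0$, so that $\theta\in\Lambda$.

Apply Proposition \ref{lef} to $J\alpha$ and multiply by $\theta$. Since $\theta\,(DI)\,J=D$ in $R$, we find
$$
D\,\varphi_*\alpha\;\in\;D\,\theta\,\big(G(Y'\times S)\otimes\Lambda\big)+\DD\otimes\Lambda .
$$
The elements $(1-\zeta)^l$, $0\le l<q-q/p$, form a basis of $\Lambda$ over $\Zp$, and their valuations are distinct modulo $\Z$. Hence the linear form ``coefficient of $1$'' sends $\theta\Lambda$ into $p^e\Zp$, where $e:=\lceil v(\theta)\rceil$. Applying this form gives the theorem. If $q=p>2nd$, then $e\ge\kappa$, and we may lower $e$ to $\kappa$.
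\end{proof}

\section{The Frobenius correspondence}\label{corr}

In this section, $Y$ is a smooth complete intersection of dimension $N:=n-s$. We call a class on $Y\times Y'$ \emph{decomposable} if it has the form $\sum_b\eta_b\times H^b$ with $\eta_b\in\QCH_b(Y)$.

\begin{proof}[Proof of Theorem \ref{frob}]
We apply Theorem \ref{key} with $S:=Y$ and $\alpha$ the structure sheaf of the diagonal. After exchanging the two factors, we get a class $\beta\in G(Y\times Y')$ and classes $\alpha_i\in G(Y)\otimes\Q$ such that
$$
[\OO_\Gamma]=p^e\beta+\sum_i\alpha_i\boxtimes h^i\qquad\text{in }G(Y\times Y')\otimes\Q .
$$
Take the component of codimension $N$ of the Chern character. On the left we obtain $[\Gamma]$, since $\Gamma$ has codimension $N$ \cite[Example 15.2.16]{Fu}. The sum on the right gives a decomposable class. Moreover $N!\,\ch_N(\beta)$ is represented by a cycle with coefficients in $\Zp$, because $N!\,\ch_N$ is an integral polynomial in the Chern classes.

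Put $e':=\max(0,e-v(N!))$, so that $e'\ge m\sigma-4n-1$. We have found an integer $u$ prime to $p$ and an integral cycle $Z_0$ such that $u[\Gamma]-p^{e'}[Z_0]$ is decomposable. Choose integers $a,a'$ with $au+a'p^{e'}=1$. Then
$$[\Gamma]-p^{e'}[aZ_0+a'\Gamma]$$
is decomposable, which proves the first assertion.

Assume now $p>2nd$. Then $N!$ is prime to $p$, and for $m=1$ we have just obtained $e'=\kappa$. For larger $m$, write $\Gamma=\Gamma_2\circ\Gamma_1$, where $\Gamma_1$ is the graph of $Y\to Y^{(p)}$ and $\Gamma_2$ is the graph of $Y^{(p)}\to Y^{(q)}$. Decomposable classes remain decomposable when composed on the right with any correspondence. They also do when composed on the left with $\Gamma_2$, because Frobenius pushes $H^b$ forward to a multiple of $H^b$. By induction on $m$, modulo decomposable classes,
$$
\Gamma\equiv p^\kappa\,\Gamma_2\circ Z_1\equiv q^\kappa\,Z_2\circ Z_1
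$$
with $Z_1$ and $Z_2$ integral.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Here $k=\F_q$ and $Y'=Y$. Write $[\Gamma]=q^\kappa[Z]+\sum_b\eta_b\times H^b$, and put $n_b:=\deg(\eta_b\cdot H^b)$. Intersecting with $H^b\times H^{N-b}$ gives
$$q^{N-b}\delta\equiv n_b\,\delta\pmod{q^\kappa\Z}.$$
As $p>d$, the integer $\delta$ is prime to $p$, so $n_b\equiv q^{N-b}$ modulo $q^\kappa\Zp$. The graph $\Gamma$ meets the diagonal transversally along $Y(\F_q)$. Hence
$$
\#Y(\F_q)\equiv\sum_{b=0}^Nn_b\equiv1+q+\dots+q^N\pmod{q^\kappa\Zp}.
$$
Since $\kappa\le N+1$, this is \eqref{AK}.
\end{proof}

\section{Cycles of small dimension}\label{chow}

We return to an arbitrary $Y$, and we assume $[k:k^p]=p^\epsilon<\infty$. The absolute Frobenius of $Y$ is then finite, and we write $\Psi$ for the direct image along it. For a point $x\in Y$ whose closure has dimension $j$, the Frobenius of the field $k(x)$ has degree $p^{j+\epsilon}$. So $\Psi$ acts on $\CH_j(Y)$ and on $\gr_jG(Y)$ as multiplication by $p^{j+\epsilon}$. We shall play this eigenvalue against the divisibility given by Theorem \ref{key}.

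Since $Y$ may be singular, we first compare these two groups.

\begin{lemma}\label{compare}
The natural map $\CH_r(Y)\otimes\Zp\to\gr_rG(Y)$ is onto, and its kernel is killed by $p^{n(r+\epsilon)}$.
\end{lemma}

\begin{proof}
We use the spectral sequence of the filtration of coherent sheaves by dimension of support \cite[\S7.5]{Qu}, tensored with $\Zp$. Its first page is
$$
E^1_{j,l}=\bigoplus_{\dim\overline{\{x\}}=j}K_{j+l}(k(x))\otimes\Zp .
$$
We have $E^2_{r,-r}=\CH_r(Y)\otimes\Zp$ and $E^\infty_{r,-r}=\gr_rG(Y)$. No nonzero differential leaves this position, so our map is onto. Its kernel is a successive extension of the images of differentials coming from subquotients of
$$\bigoplus_{\dim\overline{\{x\}}=j}k(x)^*\otimes\Zp,\qquad r+2\le j\le n .$$

The exact functor $\Psi$ preserves supports, so it acts on the spectral sequence. On $k(x)^*$ it acts by the norm along Frobenius. The norm of $u^p$ is $u^{p^{j+\epsilon}}$, so the norm of $u$ is $u^{p^{j+\epsilon-1}}$. Thus the image of the differential of index $j$ is killed by $p^{j+\epsilon-1}-p^{r+\epsilon}$. This number is $p^{r+\epsilon}$ times a unit of $\Zp$, and there are at most $n$ values of $j$.
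\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\rho:=r+\epsilon$. The hypothesis reads $\rho<\sigma$, and it implies $r\le n-s$. All the constants below depend only on $p$, $n$, $r$, $\epsilon$ and the $d_j$. Since $r,\epsilon\le n$, they can be chosen independent of $r$ and $\epsilon$.

As $\rho<\sigma$, we can fix $m$ so large that the exponent $e$ of Theorem \ref{key} satisfies
\begin{equation}\label{choice}
e>\rho\,(m+n-r)+v(\delta).
\end{equation}
The $m$-th power of the absolute Frobenius is $\varphi$ followed by the projection $Y'\to Y$. This projection is a base change of the Frobenius of $k$, so it is finite and free, and its direct image sends $\TT(Y')$ into $\TT(Y)$. Theorem \ref{key}, with $S={\rm Spec}\,k$, and Lemma \ref{stable}, with $q=p$, therefore give
\begin{equation}\label{abs}
D\,\Psi^mG(Y)\subset D\,p^e\,G(Y)+\TT(Y),\qquad p^{s(n+1)}\,\Psi\,\TT(Y)\subset\TT(Y).
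\end{equation}

Consider the operator
$$\Theta:=\prod_{j=r+1}^n\big(\Psi-p^{j+\epsilon}\big).$$
It maps $G(Y)$ into $F_rG(Y)$, and it acts on $\gr_rG(Y)$ as $p^{\rho(n-r)}$ times a unit. By \eqref{abs}, the operator $p^{sn(n+1)}\Theta$ preserves $\TT(Y)$. We put $D':=p^{sn(n+1)}D$.

Let $z\in\gr_rG(Y)$ have degree zero, and lift it to $\alpha\in F_rG(Y)$. Applying $p^{sn(n+1)}\Theta$ to the first inclusion of \eqref{abs}, we find $\beta\in G(Y)$ and $\tau\in\TT(Y)$ with
$$
D'\,\Theta\Psi^m\alpha=D'p^e\,\Theta\beta+\tau .
$$
The first two terms lie in $F_rG(Y)$, hence so does $\tau$. By Lemma \ref{basis}, the image of $\tau$ in $\gr_rG(Y)$ is $a\bar\tau_r$ for some $a\in\Zp$, where $\bar\tau_r$ is the image of $\tau_r$. Writing $y$ for the image of $\Theta\beta$, we obtain
$$
D'u\,p^{\rho(m+n-r)}\,z=D'p^e\,y+a\,\bar\tau_r
$$
with $u$ a unit. Taking degrees gives $a\delta=-D'p^e\deg y$. Thus
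$$
\delta\,D'u\,p^{\rho(m+n-r)}\,z=D'p^e\,\big(\delta y-(\deg y)\,\bar\tau_r\big),
$$
and the class in parentheses has degree zero.

Let $c_1$ be the valuation of the coefficient of $z$ on the left, and let $B\subset\gr_rG(Y)$ be the submodule of classes of degree zero. By \eqref{choice}, we have shown that
$$p^{c_1}B=p^{c_1+1}B .$$
By Lemma \ref{compare}, the module $\CH_r(Y)^0\otimes\Zp$ maps onto $B$ with kernel killed by $p^{n\rho}$. So, with $c:=c_1+n\rho$, the group
$$p^c\,\CH_r(Y)^0/p^{c+1}\CH_r(Y)^0$$
vanishes after tensoring with $\Zp$. As it is killed by $p$, it is zero. This proves that $p^c\,\CH_r(Y)^0$ is $p$-divisible.

Finally, $\dim Y\ge n-s\ge r$, so the degree map on $\CH_r(Y)$ is nonzero and
$$\CH_r(Y)\simeq\CH_r(Y)^0\oplus\Z .$$
The $p$-adic completion of the first summand is killed by $p^c$, which gives the stated isomorphism with $\Q_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bass}]
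Let $r<\sigma$. As $Y$ is smooth, $K_0(Y)$ is also the Grothendieck group of coherent sheaves. If it is finitely generated, then the module $B$ in the previous proof is finitely generated over $\Zp$. Since $p^{c_1}B=p^{c_1+1}B$, Nakayama's lemma gives $p^{c_1}B=0$. By Lemma \ref{compare}, the group $\CH_r(Y)^0$ is torsion, so $\QCH_r(Y)$ is trivial. The last assertion follows because Chow groups over $\overline\F_p$ are direct limits of Chow groups over finite fields.
\end{proof}

\end{document}
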